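\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\one}{{\bf 1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title[Calogero-Moser lattices after wave breaking]{Approximation of Calogero-Moser lattices by multi-phase waves after wave breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that long waves of any amplitude in the Calogero-Moser lattice obey Whitham's modulation theory at every macroscopic time: outside a set of vanishing measure, the individual particles follow explicit multi-phase solutions. The initial profiles need only be of bounded variation, and external and mean-field forces are allowed.
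\end{abstract}
\maketitle

\section{Introduction}
The Calogero-Moser lattice is
\be\label{CM}
\ddot x_j=\sum_{k\ne j}\frac{2}{(x_j-x_k)^3}.
\ee
The positions $x_j(t)\in\R$ increase with $j$, which ranges over $\Z$ or an interval of $\Z$. We write $p_j:=\dot x_j$.

Ingimarson \& Pego \cite{IP} found formally, and Wright \cite{W} proved, that right-moving waves of length $1/\ep$ and amplitude $\ep$ obey the Benjamin-Ono equation. At that amplitude dispersion balances the nonlinearity. When the amplitude is of order one it does not. The wave steepens and breaks in a time of order $1/\ep$, and oscillations appear on the scale of the lattice spacing. This article determines what the particles do from then on.

We treat the more general system
\be\label{CMF}
\ddot x_j=\sum_{k\ne j}\frac{2}{(x_j-x_k)^3}+f_j,\qquad
f_j:=\ep F(\ep x_j,\ep t)+\ep^2\sum_k K(\ep x_j-\ep x_k),
\ee
where $F\in C^1(\R^2)$ is bounded along with its first derivatives and $K\in C^1_c(\R)$. These forces have an effect of order one over times of order $1/\ep$, and in general they destroy the conservation laws of \eqref{CM}. Three ingredients go into the statement.

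{\it The initial data.} For each $\ep\in(0,1]$ take data such that
\be\label{H1}
|p_j(0)|\le C_0\quad\text{and}\quad x_{j+1}(0)-x_j(0)\ge 1/C_0
\ee
with $C_0$ independent of $j$ and $\ep$. Let $e_j:=\frac12p_j^2+\frac12\sum_{k\neq j}(x_j-x_k)^{-2}$. We assume that at $t=0$, for all $\varphi\in C_c(\R)$,
\be\label{H2}
\lim_{\ep\to0}\ \ep\sum_j\varphi(\ep x_j)\,(1,p_j,e_j)
=\int\varphi\,\Big(\rho_0,\ \rho_0u_0,\ \frac{\rho_0u_0^2}{2}+\frac{\pi^2\rho_0^3}{6}\Big)\,dX,
\ee
where $\rho_0\ge0$ and $u_0$ are bounded functions of locally bounded variation. A lattice at rest with density $\rho$ has energy density $\pi^2\rho^3/6$, so \eqref{H2} says that the data carry no heat. By dominated convergence it holds for the usual long-wave data
\be\label{lw}
x_0(0)=0,\qquad x_{j+1}(0)-x_j(0)=1+r(\ep j),\qquad p_j(0)=v(\ep j)
\ee
whenever $r,v$ are bounded and of locally bounded variation and $\inf r>-1$.

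{\it The macroscopic motion.} Put $\la_\pm:=u_0\pm\pi\rho_0$ and
$$
\Omega_0:=\{(X,\la):\la_-(X)<\la<\la_+(X)\}.
$$
Let $\Omega_T$ be the image of $\Omega_0$ under the flow $\Phi_T$ of
\be\label{vlasov}
\frac{dX}{dT}=\la,\qquad \frac{d\la}{dT}=F(X,T)+(K*\rho_T)(X),
\ee
where
$$
E(X,T):=\{\la:(X,\la)\in\Omega_T\}\quad\text{and}\quad \rho_T(X):=|E(X,T)|/2\pi .
$$
We will see that this determines $\Phi_T$ uniquely. If $F=K=0$ then simply
\be\label{free}
E(X,T)=\{\la:\la_-(X-\la T)<\la<\la_+(X-\la T)\}.
\ee

{\it The microscopic motion.} A {\it band set} is a set $E=\bigcup_{m=1}^n[a_m,b_m]$ with $a_1<b_1<a_2<\dots<b_n$. Its wave numbers and frequencies are
$$
\kappa_m:=b_m-a_m\quad\text{and}\quad\omega_m:=(b_m^2-a_m^2)/2.
$$
Because the endpoints interlace, there are $A_m>0$ with
\be\label{A}
\prod_{m=1}^n\frac{b_m-z}{a_m-z}=1+\sum_{m=1}^n\frac{A_m^2}{a_m-z}.
\ee
Let $O$ be the matrix whose $m$-th row is the unit vector in the direction of $(A_l/(b_m-a_l))_{l=1}^n$. For $\theta\in\T^n:=(\R/2\pi\Z)^n$, the roots $x=x_j(t)$ of
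\be\label{det}
\det\Big(\diag\big(e^{i(\theta_m-\kappa_mx+\omega_mt)}\big)-O\Big)=0
\ee
are real and solve \eqref{CM} (Proposition \ref{waves}). We call this solution a {\it multi-phase wave} and put $W(E,\theta):=\{(x_j(0),\dot x_j(0))\}_j$. For $n=1$ it is a uniform lattice moving at constant speed. For $n=0$ we take it to be empty.

A {\it configuration} is a locally finite set of pairs $(x_j,p_j)$. Fix a bounded metric $d$ for vague convergence of the associated counting measures. Two configurations are close when their particles nearly agree, one by one, in position and velocity on a large window about the origin. The solution of \eqref{CMF} seen from the macroscopic point $(X,T)$ is
$$
\gamma^\ep(X,T):=\big\{\big(x_j(T/\ep)-X/\ep,\ p_j(T/\ep)\big)\big\}_j .
$$
We prove the following.

\begin{theorem}\label{main}
Assume \eqref{H1} and \eqref{H2}. Then the solution of \eqref{CMF} is global. Fix any $T\in\R$. For almost every $X$ the set $E(X,T)$ is a band set, up to finitely many points, and the following hold as $\ep\to0$.

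\smallskip\noindent{\rm(a)} At time $T/\ep$, for all $\varphi\in C_c(\R)$,
$$
\ep\sum_j\varphi(\ep x_j)\,(1,p_j,e_j)\to\frac1{2\pi}\int\varphi(X)\int_{E(X,T)}\big(1,\la,\tfrac12\la^2\big)\,d\la\,dX.
$$

\noindent{\rm(b)} For all $R,S>0$, with $\omega$ the frequency vector of $E(X,T)$,
$$
\int_{-R}^R\ \min_\theta\ \max_{|s|\le S}\ d\Big(\gamma^\ep(X,T+\ep s),\ W\big(E(X,T),\theta+s\omega\big)\Big)\,dX\to0 .
$$

\noindent{\rm(c)} Let $B$ be a bounded measurable set of points $X$ at which the wave numbers of $E(X,T)$ are rationally independent. Then the phases are equidistributed on $B$: for every bounded continuous $\Psi$,
$$
\int_B\Psi\big(\gamma^\ep(X,T)\big)\,dX\to\int_B\int_{\T^n}\Psi\big(W(E(X,T),\theta)\big)\,\frac{d\theta}{(2\pi)^n}\,dX,
$$
where $n=n(X,T)$ is the number of bands.

\smallskip\noindent{\rm(d)} Suppose that $F=K=0$, that $\rho_0>0$, and that each of $\la_\pm$ is real analytic and either constant or transcendental. Then for all but countably many $T$ the wave numbers are rationally independent for almost every $X$.
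\end{theorem}

\begin{remark}
Where they are smooth, the endpoints of $E(X,T)$ solve
$$
\partial_T\la+\la\,\partial_X\la=F+K*\rho_T.
$$
These are the Whitham equations of the lattice. For $n=1$ they are the Euler equations with pressure $\pi^2\rho^3/3$. For small unforced right-moving waves, the equation for the upper endpoint is the dispersionless part of the Benjamin-Ono equation in \cite{W}. Breaking creates new bands, and the theorem puts no limit on their number. In {\rm(d)}, transcendental means that the graph lies in no algebraic curve. This covers all analytic periodic profiles, including the sine wave of Fermi, Pasta, Ulam and Tsingou.
\end{remark}

\begin{remark}
The data $x_j(0)=j$, $p_j(0)=-v\sgn j$ do not depend on $\ep$. Taking $T=1$ and $\ep=1/t$ gives the long-time behavior of this shock problem for \eqref{CM}, in measure with respect to $\xi=x/t$. For $0<v<\pi$, \eqref{free} shows a lattice at rest of density $1+v/\pi$ on $|\xi|<\pi-v$. On $\pi-v<\xi<\pi+v$ there is a dispersive shock with bands $[-\pi-v,\pi-v]\cup[\xi,\pi+v]$. For $v>\pi$ the center $|\xi|<v-\pi$ has two bands of equal length, so binary oscillations persist there. Compare the Toda shock problem \cite{VDO}.
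\end{remark}

\begin{remark}
Hypothesis \eqref{H2} is insensitive to bounded translations and to changing the velocities of $o(1/\ep)$ particles. So it cannot determine $\theta$, give a rate, or give convergence uniformly in $X$. Theorem \ref{main} does not contain the theorem of \cite{W}, which concerns smaller waves over longer times and allows other power laws. We use the inverse-square potential in an essential way.
\end{remark}

\begin{remark}
The macroscopic picture is due to physicists. Polychronakos \cite{P} related waves in this system to a Fermi sea. Bulchandani, Kulkarni, Moore \& Cao \cite{BKMC} derived the kinetic equation behind {\rm(a)} at a physical level of rigor and tested it numerically in traps. Bulchandani \& Essler \cite{BE} give an exact transport equation for the quantum model. Determinant formulas for multi-phase solutions of the continuum equations are in \cite{ABW}, and for Benjamin-Ono, with its Whitham equations, in \cite{DK}. The periodic waves of \cite{IP} have two bands. Zero sets of the form \eqref{det} are among the Fourier quasicrystals of Kurasov \& Sarnak \cite{KS}. What is new here is the proof that general data produce these waves.
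\end{remark}

\begin{remark}
Rigorous results past breaking go back to Lax \& Levermore \cite{LL} for KdV; see \cite{DM} for the Toda lattice. The oscillations themselves have been computed, phases included, from exact solution formulas: for a class of analytic KdV data in \cite{DVZ}, and for rational Benjamin-Ono data in \cite{BGGM} (see the survey \cite{GGM}). We use no formula for the solution. As in the theory of hydrodynamic limits \cite{OVY}, we pass to translation invariant local limits and classify them. In \cite{OVY} the classification needs added noise. Here it comes from a rigidity theorem in the spirit of Kotani theory \cite{K}, proved by identifying the density of states with a Krein spectral shift function. Spectral shifts were used to study Benjamin-Ono multi-phase solutions in \cite{Moll}.
\end{remark}

Section \ref{transport section} shows that the local spectrum of the Lax matrix is transported by \eqref{vlasov}. Section \ref{rigid section}, the heart of the article, shows that this spectrum determines the local configuration up to phases. Section \ref{main section} combines the two to prove Theorem \ref{main}.

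\section{Rigorous transport of the local spectrum}\label{transport section}

\subsection{The Lax matrix}
Moser's Lax matrix \cite{M} of a configuration $\gamma$ with distinct positions is the Hermitian matrix
$$
L_{jj}:=p_j,\qquad L_{jk}:=\frac{i}{x_j-x_k}\quad(j\ne k).
$$
Note that $(L^2)_{jj}=2e_j$. Let $\X_\Lambda$ be the set of configurations, possibly finite or empty, with $\|L\|\le\Lambda$ on $\ell^2$. These satisfy
\be\label{sep}
|p_j|\le\Lambda\quad\text{and}\quad|x_j-x_k|\ge|j-k|/\Lambda .
\ee
The norm bound is a closed condition on finite submatrices, so $\X_\Lambda$ is compact. Conversely, Montgomery \& Vaughan \cite{MV} proved that the off-diagonal part of $L$ has norm at most $\pi/\delta$ when all gaps are at least $\delta$. Thus \eqref{H1} gives $\|L(0)\|\le(1+\pi)C_0$.

\begin{lemma}\label{local}
Let $h$ be a polynomial and $\zeta\in C_c(\R)$. Then $\sum_j\zeta(x_j)h(L)_{jj}$ is continuous on $\X_\Lambda$, and
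$$
\lim_{R\to\infty}\ \sup_{\gamma\in\X_\Lambda}\ \sup_j\sum_{k:\,|x_k-x_j|>R}|h(L)_{kj}|^2=0.
$$
\end{lemma}
\begin{proof}
Both claims follow by induction on the degree. By \eqref{sep}, the part of a row or column of $L$ at distance more than $R$ has $\ell^2$ norm $O(R^{-1/2})$. So in $(L^{r+1})_{jk}=\sum_lL_{jl}(L^r)_{lk}$ the terms with $|x_l-x_j|>R$ contribute $O(R^{-1/2})$, and continuity of the entries passes from $L^r$ to $L^{r+1}$.

For the second claim, cut off the $j$-th column of $L^r$ at a large distance $R'$. The discarded part is uniformly small, and stays so after applying $L$. The rest is mapped to a combination of $O(R')$ nearby columns of $L$ with bounded coefficients, whose tail is uniformly small as $R\to\infty$.
\end{proof}

\subsection{Global existence}
By a solution we mean one whose velocities and inverse gaps are bounded, uniformly in $j$, on bounded time intervals.

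\begin{lemma}\label{global}
Let $\ep\in[0,1]$. For data satisfying \eqref{H1}, the system \eqref{CMF} has a unique global solution. For each $T_0$ there is $\Lambda$, independent of $\ep$, such that it lies in $\X_\Lambda$ whenever $\ep|t|\le T_0$.
\end{lemma}
\begin{proof}
In the variables $(x_j-x_j(0),p_j)\in\ell^\infty\times\ell^\infty$ the vector field is Lipschitz where the gaps are bounded below. So there is a unique local solution, and by \eqref{sep} it continues while $\|L\|$ is bounded. Put
$$
M_{jk}:=\frac{i}{(x_j-x_k)^2}\quad(j\ne k),\qquad M_{jj}:=-\sum_{k\ne j}M_{jk}.
$$
By Schur's test, $M$ is bounded, skew-adjoint and norm continuous in $t$, and $L$ is $C^1$ in norm. We have
\be\label{lax}
\dot L=[M,L]+\diag(f_j).
\ee
On the diagonal this is \eqref{CMF}. Off the diagonal, the terms of $[M,L]_{jk}$ containing velocities give $\dot L_{jk}$. The others cancel by the identity $a^{-2}b^{-1}-a^{-1}b^{-2}=(a^{-2}-b^{-2})/(a+b)$ with $a=x_j-x_l$ and $b=x_l-x_k$.

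Let $U$ be the unitary solution of $\dot U=MU$, $U(0)=I$. Then $\frac{d}{dt}U^*LU=U^*\diag(f_j)U$. By \eqref{sep}, $\|f\|_{\ell^\infty}\le C\ep(1+\|L\|)$. Gr\"onwall's inequality gives $1+\|L(t)\|\le(1+\|L(0)\|)e^{C\ep|t|}$.
\end{proof}

\subsection{The kinetic equation}
Define a positive measure $\mu^\ep_T$ on the $(X,\la)$-plane by
$$
\int\varphi(X)h(\la)\,d\mu_T^\ep:=\ep\sum_j\varphi(\ep x_j)\,h(L)_{jj}\Big|_{t=T/\ep}.
$$
For $|T|\le T_0$ it is supported in $|\la|\le\Lambda$, and its mass on vertical strips of unit width is uniformly bounded.

\begin{proposition}\label{transport}
Assume \eqref{H1} and that $\mu_0^\ep\to\mu_0$ vaguely. Then $\mu_T^\ep\to\mu_T:=(\Phi_T)_*\mu_0$ for every $T$. Here $\Phi_T$ is the unique flow, with force bounded on bounded time intervals, which solves \eqref{vlasov} with $\rho_T$ the $X$-marginal of $\mu_T$.
\end{proposition}

\begin{proof}
{\bf Part 1: the residual.} Let $\rho_T^\ep$ be the $X$-marginal of $\mu^\ep_T$ and $\F^\ep:=F+K*\rho_T^\ep$. Then $f_j=\ep\F^\ep(\ep x_j,T)$, and $\F^\ep$ and $\partial_X\F^\ep$ are uniformly bounded for $|T|\le T_0$. Take $\varphi\in C_c^\infty$ and $h(\la)=\la^r$. Write $H:=h(L)$ and $X_j:=\ep x_j$. Using \eqref{lax} and $M_{jk}=L_{jk}/(x_j-x_k)$ we get
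\begin{align*}
\frac{d}{dT}\int\varphi h\,d\mu^\ep_T
={}&\ep\sum_j\varphi'(X_j)p_jH_{jj}
+\ep\sum_{j\ne k}\frac{\varphi(X_j)-\varphi(X_k)}{X_j-X_k}L_{jk}H_{kj}\\
&+\ep\sum_j\varphi(X_j)\sum_{a+b=r-1}\sum_k(L^a)_{jk}\,\F^\ep(X_k,T)\,(L^b)_{kj}.
\end{align*}

In the second term, replace the difference quotient by $\varphi'(X_j)$. The two differ by at most $C\min(|X_j-X_k|,1)$. They agree unless $j$ or $k$ is in $J:=\{l:X_l\in\supp\varphi\}$, which has $O(1/\ep)$ elements. By \eqref{sep}, $\sum_{k}\min(\ep,|x_j-x_k|^{-1})^2\le C\ep$. So Cauchy-Schwarz bounds the error by
$$
C\ep\sum_{j\in J}\sum_{k\neq j}\min\big(\ep,|x_j-x_k|^{-1}\big)\,|H_{kj}|\le C\ep^{1/2}.
$$
After the replacement the first two terms add up to $\ep\sum_j\varphi'(X_j)(LH)_{jj}$.

In the third term, replace $\F^\ep(X_k,T)$ by $\F^\ep(X_j,T)$. The error from $|x_k-x_j|\le R$ is $O(\ep R)$. The remaining error is uniformly small for large $R$, by Lemma \ref{local}. Therefore, uniformly for $|T|\le T_0$,
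\be\label{weak}
\frac{d}{dT}\int\varphi h\,d\mu^\ep_T=\int\big(\la\varphi'h+\F^\ep\varphi h'\big)\,d\mu_T^\ep+o(1).
\ee

{\bf Part 2: the limit.} The right side of \eqref{weak} is bounded. By Arzel\`a-Ascoli, any sequence $\ep\to0$ has a subsequence along which $\mu_T^\ep\to\mu_T$ for all $T$, with $\mu_T$ vaguely continuous in $T$. Then $\F^\ep\to\F:=F+K*\rho_T$ locally uniformly. Sums of products $\varphi h$ approximate any test function in $C^1$ on the strip $|\la|\le\Lambda$, so
$$
\partial_T\mu+\partial_X(\la\mu)+\partial_\la(\F\mu)=0 .
$$
Both $\F$ and $\partial_X\F$ are bounded and continuous, so the field $(\la,\F)$ has a $C^1$ flow $\Phi_T$. Testing against functions that are constant along this flow gives $\mu_T=(\Phi_T)_*\mu_0$.

It remains to prove uniqueness, which also gives convergence of the whole family. Let $\Phi,\tilde\Phi$ be two such flows and $\delta(T):=\sup_{\supp\mu_0}|\Phi_T-\tilde\Phi_T|$, which is finite. We have $K*\rho_T(X)=\int K(X-\Phi^1_T)\,d\mu_0$, where $\Phi^1_T$ is the first component. Only points starting within a bounded distance of $X$ contribute. So the two forces differ by at most $C\delta(T)$, and Gr\"onwall's inequality gives $\delta=0$.
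\end{proof}

\section{A general rigidity theorem}\label{rigid section}
Proposition \ref{transport} only concerns averages over many particles. To say something about individual particles we need an inverse spectral theorem. We first construct the multi-phase waves, and then show that they are characterized by their density of states. Inner products are linear in the second argument.

\subsection{Multi-phase waves}
Fix a nonempty band set $E$. Setting $z=b_m$ in \eqref{A} gives $\sum_lA_l^2/(b_m-a_l)=1$. It follows that the $m$-th row of $O$ is an eigenvector of the symmetric matrix $\diag(a)+AA^{\sf T}$ with eigenvalue $b_m$. So $O$ is orthogonal and
\be\label{OO}
O^{\sf T}\diag(b)\,O=\diag(a)+AA^{\sf T}.
\ee
Let $Y_\theta$ be the operator $i\,d/d\la$ in $L^2(E)$, acting on functions that are $H^1$ on each band and satisfy
\be\label{BC}
e^{i\theta_m}w(b_m)=\sum_lO_{ml}\,w(a_l),\qquad m=1,\dots,n.
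\ee
This boundary condition is unitary, so $Y_\theta$ is self-adjoint with compact resolvent. Put $\ell(w):=\sum_mA_mw(a_m)$. The next result adapts the projection method of \cite{OP}.

\begin{proposition}\label{waves}
The roots $x_j$ of \eqref{det} at $t=0$ are the eigenvalues of $Y_\theta$. Each has exactly one eigenfunction $w_j$ with $\ell(w_j)=1$. The roots $x_j(t)$ solve \eqref{CM}, and the Lax matrix of $W(E,\theta)$ satisfies
\be\label{hL}
h(L)_{jk}=\int_Eh(\la)\,w_j\overline{w_k}\,d\la .
\ee
For fixed $n$, $W(E,\theta)$ is continuous in $\theta$ and the endpoints of $E$.
\end{proposition}
\begin{proof}
A solution of $iw'=xw$ equals $c_me^{-ix(\la-a_m)}$ on the $m$-th band. It satisfies \eqref{BC} exactly when $c$ is in the kernel of the matrix in \eqref{det} with $t=0$. This is the first claim, and it shows that the roots are real.

For $v,w$ in the domain of $Y_\theta$, integration by parts, \eqref{BC} and \eqref{OO} give
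\be\label{comm}
\langle Y_\theta v,\la w\rangle-\langle\la v,Y_\theta w\rangle=-i\int_E\la\,(\bar vw)'\,d\la=i\langle v,w\rangle-i\,\overline{\ell(v)}\,\ell(w).
\ee
Taking $v=w$ to be an eigenfunction, we get $|\ell(w)|=\|w\|$. So $\ell$ is injective on each eigenspace, the eigenvalues are simple, and the $w_j$ form an orthonormal basis. Taking $v=w_k$ and $w=w_j$ with $j\ne k$, we get
\be\label{offdiag}
\int_E\la\,w_j\overline{w_k}\,d\la=\frac{i}{x_j-x_k}.
\ee

Multiplication by $e^{-it(\la^2-a_m^2)/2}$ on the $m$-th band is unitary, commutes with $\la$, and conjugates $Y_\theta+t\la$ to $Y_{\theta+t\omega}$. So the $x_j(t)$ are the eigenvalues of the analytic family $Y_\theta+t\la$, and they are simple for every real $t$. First and second order perturbation theory give, at $t=0$,
$$
\dot x_j=\int_E\la|w_j|^2d\la\quad\text{and}\quad
\ddot x_j=2\sum_{k\ne j}\frac{|\langle w_k,\la w_j\rangle|^2}{x_j-x_k}=\sum_{k\ne j}\frac2{(x_j-x_k)^3}.
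$$
Since $\theta$ is arbitrary, \eqref{CM} holds for all $t$. The formula for $\dot x_j$ and \eqref{offdiag} say that $L$ is the matrix of multiplication by $\la$ in the basis $\overline{w_j}$. This gives \eqref{hL}, and $W(E,\theta)\in\X_\Lambda$ when $E\subset[-\Lambda,\Lambda]$.

Finally, let the parameters converge. The roots are uniformly separated, and they converge by Hurwitz's theorem. The coefficients of $w_j$ are bounded because $\sum\kappa_m|c_m|^2=1$, and they converge because the normalized eigenfunction of the limit is unique. Hence $p_j=\sum\omega_m|c_m|^2$ converges too.
\end{proof}

Let $\tau_s$ subtract $s$ from every position. By \eqref{det},
\be\label{shift}
\tau_sW(E,\theta)=W(E,\theta-s\kappa).
\ee
So $\W_E:=\{W(E,\theta):\theta\in\T^n\}$ is compact and translation invariant.

\subsection{Rigidity in general}
Let $P$ be a probability measure on $\X_\Lambda$ that is invariant under all $\tau_s$. Its {\it density of states} is the finite measure $\nu_P$ given by
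\be\label{dos}
\int h\,d\nu_P:=\int\sum_j\zeta(x_j)\,h(L)_{jj}\,dP .
\ee
Here $\zeta$ is any bounded, compactly supported function with integral one. By invariance the choice does not matter.

\begin{theorem}\label{rigid}
For every such $P$ we have $d\nu_P=g(\la)\,d\la/2\pi$ with $0\le g\le1$. If $g$ is the indicator function of a band set $E$, then $P(\W_E)=1$.
\end{theorem}

We do not assume that $P$ is invariant in time. This is why Theorem \ref{main} needs no average over $T$.

\begin{proof}
It is enough to treat ergodic $P$. Indeed, $\nu_P$ is the average of the densities of states of the ergodic components. If each of these has $0\le g\le1$ and the average has $g=1_E$, then almost all of them have $g=1_E$. If $\nu_P=0$ the configuration is almost surely empty and there is nothing to prove. So let $P$ be ergodic with $\nu_P\ne0$. Then almost every configuration is infinite in both directions.

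{\bf Part 1: the Palm space.} Let $P_0$ be the unnormalized Palm measure,
$$
\int u\,dP_0:=\int\sum_{x_j\in[0,1)}u(\tau_{x_j}\gamma)\,dP .
$$
It lives on configurations with a particle at the origin, which we label $0$. For a function $u$ on these, write $u_j:=u(\tau_{x_j}\gamma)$. We use three standard facts \cite[Chapters 12 and 13]{DVJ}:
\begin{itemize}
\item the maps $\gamma\mapsto\tau_{x_j}\gamma$ preserve $P_0$;
\item a translation invariant event is $P$-null if and only if it is $P_0$-null;
\item for integrable $u$, $(2R)^{-1}\sum_{|x_k|\le R}u_k\to\int u\,dP_0$ almost everywhere as $R\to\infty$.
\end{itemize}
By definition, $\int h\,d\nu_P=\int h(L)_{00}\,dP_0$.

Let $\HH:=L^2(P_0)$ and let $\one\in\HH$ be the constant function. Suppose $Q(\gamma)$ is a Hermitian matrix indexed by the particles, unchanged when $\gamma$ is translated, with $|Q_{jk}|\le C(1+|j-k|)^{-2}$. By the first fact, $u\mapsto\sum_kQ_{0k}u_k$ is a bounded self-adjoint operator on $\HH$, which we also call $Q$, and
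$$
\langle u,Qu\rangle_\HH=\lim_{N\to\infty}\frac1N\int\sum_{j,k=1}^N\overline{u_j}\,Q_{jk}u_k\,dP_0 .
$$
So inequalities between such matrices on $\ell^2$ carry over to $\HH$.

{\bf Part 2: two versions of the Lax operator.} The entries of $L$ decay too slowly for this construction. For real $\eta\neq0$ put
$$
\chi_\eta(x):=\frac1{1-i\eta x}=\int_0^\infty e^{-s}e^{is\eta x}\,ds
\quad\text{and}\quad L^\eta_{jk}:=L_{jk}\,\chi_\eta(x_k-x_j).
$$
Part 1 applies to $L^\eta$. It is an average of unitary conjugates of $L$, so its norm is at most $\Lambda$ on $\ell^2$ and hence on $\HH$. Since $\chi_\eta-1=i\eta x\chi_\eta$,
\be\label{Leta}
L^\eta_{jk}+\eta\delta_{jk}=L_{jk}+\eta\chi_\eta(x_k-x_j).
\ee
Also
$$
\eta\chi_\eta(x)=\int e^{i\xi x}q_\eta(\xi)\,d\xi,\qquad q_\eta(\xi):=\sgn(\eta)\,e^{-\xi/\eta}\,1_{\{\xi/\eta>0\}},
$$
and $q_\eta(\xi)$ is nondecreasing in $\eta$. So $L^\eta+\eta$ is nondecreasing in $\eta$ on $\ell^2$, and hence on $\HH$. Therefore the strong limits
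$$
L_\pm:=\lim_{\eta\to0^\pm}L^\eta
$$
exist on $\HH$ and are bounded and self-adjoint.

These limits differ. For $\eta>0$, \eqref{Leta} gives
$$
(L^\eta-L^{-\eta}+2\eta)u=\sum_k\frac{2\eta}{1+\eta^2x_k^2}\,u_k .
$$
The kernel is $2\pi$ times a Poisson kernel of width $1/\eta$, which is a mixture of uniform densities on symmetric intervals. By the third fact the sum tends almost everywhere to $2\pi\int u\,dP_0$. Thus
\be\label{rankone}
L_+=L_-+2\pi\langle\one,\cdot\rangle\one .
\ee

{\bf Part 3: the resolvent identity.} The next lemma links the operators $L_\pm$ on $\HH$ to the Lax matrix of a single configuration.

\begin{lemma}\label{key}
For nonreal $z$, let $G:=(L-z)^{-1}$ on $\ell^2$ and $u^\pm(z):=(L_\pm-z)^{-1}\one\in\HH$. Then $P_0$-almost everywhere, for all $j$ and $k$,
\be\label{keyid}
(G^2)_{jk}+i(x_j-x_k)G_{jk}=u^+(z)_j\ \overline{u^-(\bar z)_k}.
\ee
\end{lemma}
\begin{proof}
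Let $u:=u^+(z)$ and $0<\eta<1$, and let $\chi\in\ell^2$ be the sequence $\chi_j:=\chi_\eta(x_j)$. Products of sequences are taken entrywise. By \eqref{sep} and the first fact, $\sum_k|u_k|/(1+k^2)<\infty$ almost everywhere, and
\be\label{chiu}
\int\|\chi u\|_{\ell^2}^2\,dP_0\le C/\eta .
\ee
The series below converge absolutely, as their coefficients are $O(k^{-2})$.

By \eqref{Leta},
$$
(L^\eta u+\eta u)_j-(L^\eta u+\eta u)_0=\sum_k(L_{jk}-L_{0k})u_k-i\eta^2x_j\sum_k\chi_\eta(x_k-x_j)\chi_\eta(x_k)u_k .
$$
The last sum has norm $O(1/\eta)$ in $\HH$, by \eqref{sep}. Letting $\eta\to0$ gives
\be\label{diff}
(L_+u)_j-(L_+u)_0=\sum_k(L_{jk}-L_{0k})u_k .
\ee

Next, $\chi_k-\chi_j=i\eta(x_k-x_j)\chi_j\chi_k$, so for all $j$ and $k$
\be\label{chicomm}
L_{jk}(\chi_k-\chi_j)=\eta\chi_j\chi_k-\eta\chi_j^2\delta_{jk}.
\ee
This, followed by \eqref{diff} and \eqref{Leta}, yields
$$
\frac{(L(\chi u))_j}{\chi_j}+\eta\chi_ju_j=\sum_k(L_{jk}+\eta\chi_k)u_k=(L_+u)_j+c_\eta,
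$$
where $c_\eta:=(L^\eta u+\eta u-L_+u)_0$. The number $c_\eta$ does not depend on $j$, and $c_\eta\to0$ in $\HH$. Since $L_+u=zu+\one$, we obtain the identity
$$
(L-z)(\chi u)=(1+c_\eta)\chi-\eta\chi^2u
$$
in $\ell^2$. By \eqref{chiu}, the $\ell^2$ norm of the last term tends to zero in measure. Applying $G$, we conclude that $(G\chi)_j\to u^+(z)_j$ in measure. The same argument with $-\eta$ and $\bar z$ shows that $(G^*\bar\chi)_k\to u^-(\bar z)_k$ in measure.

The left side of \eqref{chicomm} is the matrix of $[L,\diag\chi]$. Multiplying by $G$ on both sides and dividing by $\eta$ gives
$$
\frac{\chi_j-\chi_k}{\eta}\,G_{jk}=(G\chi)_j\,\overline{(G^*\bar\chi)_k}-\big(G\diag(\chi^2)G\big)_{jk}.
$$
As $\eta\to0$, $(\chi_j-\chi_k)/\eta\to i(x_j-x_k)$ and $\diag(\chi^2)\to I$ strongly. This proves \eqref{keyid}.
\end{proof}

{\bf Part 4: the bound on the density of states.} Let
$$
D(z):=1+2\pi\langle\one,(L_--z)^{-1}\one\rangle .
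$$
It maps the upper half-plane to itself. By \eqref{rankone}, $u^+(z)=u^-(z)/D(z)$. Take $j=k=0$ in \eqref{keyid} and integrate against $P_0$:
$$
\int\frac{d\nu_P(\la)}{(\la-z)^2}=\frac{\langle u^-(\bar z),u^-(z)\rangle}{D(z)}=\frac{D'(z)}{2\pi D(z)}.
$$
Since $D(\infty)=1$, the principal logarithm satisfies
\be\label{krein}
\log D(z)=2\pi\int\frac{d\nu_P(\la)}{\la-z}.
\ee
In the upper half-plane the left side has imaginary part in $(0,\pi)$. Stieltjes inversion gives $2\pi\,d\nu_P=g\,d\la$ with $0\le g\le1$. (In other words, $g$ is the spectral shift function of the pair $L_\pm$.)

{\bf Part 5: the case $g=1_E$.} Now \eqref{krein} says that $D$ is the rational function \eqref{A}. So the spectral measure of $L_-$ at $\one$ is $(2\pi)^{-1}\sum A_m^2\delta_{a_m}$. Hence there are orthogonal $\phi^1,\dots,\phi^n\in\HH$ with
$$
L_-\phi^m=a_m\phi^m,\qquad\|\phi^m\|^2=\frac1{2\pi},\qquad\sum_mA_m\phi^m=\one .
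$$
By \eqref{rankone}, $L_+$ preserves their span and acts there by the matrix $\diag(a)+AA^{\sf T}$. By \eqref{OO}, $\psi^m:=\sum_lO_{ml}\phi^l$ is an eigenvector of $L_+$ with eigenvalue $b_m$, and it has the same norm as $\phi^m$.

On this span, expand the left side of
$$
(L_--z)^{-1}-(L_+-z)^{-1}=2\pi\langle u^-(\bar z),\cdot\rangle\,u^+(z)
$$
in eigenvectors. The result is an identity between $n\times n$ coefficient matrices, and it gives
\be\label{poles}
u^+(z)_j\,\overline{u^-(\bar z)_k}=\sum_m\left(\frac{\phi^m_j\overline{\phi^m_k}}{a_m-z}-\frac{\psi^m_j\overline{\psi^m_k}}{b_m-z}\right).
\ee

Let $\sigma_{jk}$ be the spectral measures of the Lax matrix, so that $h(L)_{jk}=\int h\,d\sigma_{jk}$. Because $\nu_P$ is supported in $E$, so are all the $\sigma_{jk}$ for $P_0$-almost every $\gamma$. Fix such a $\gamma$ for which, in addition, $\sum_mA_m\phi_j^m=1$ for all $j$, and \eqref{keyid} and \eqref{poles} hold for a countable dense set of $z$.

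The left side of \eqref{keyid} is the Cauchy transform of the distribution $\sigma_{jk}'+i(x_j-x_k)\sigma_{jk}$. A compactly supported distribution is determined by its Cauchy transform, so
$$
\sigma_{jk}'+i(x_j-x_k)\sigma_{jk}=\sum_m\Big(\phi^m_j\overline{\phi^m_k}\,\delta_{a_m}-\psi^m_j\overline{\psi^m_k}\,\delta_{b_m}\Big).
$$
Thus $e^{i(x_j-x_k)\la}\sigma_{jk}$ is a step function with jumps only at the endpoints, and it vanishes off $E$. The jumps at the $a_m$ show that
\be\label{sigma}
d\sigma_{jk}=w_j\overline{w_k}\,d\la,\quad\text{where}\quad w_j(\la):=\phi^m_j\,e^{-ix_j(\la-a_m)}\ \text{ on }[a_m,b_m].
\ee
The jump at $b_m$ then shows that
$$
w_j(b_m)\overline{w_k(b_m)}=\psi^m_j\overline{\psi^m_k}\quad\text{for all }j,k .
$$
Two sequences related in this way differ by a constant of modulus one. So there is $\theta_m$, independent of $j$, with
$$
e^{i\theta_m}w_j(b_m)=\psi^m_j=\sum_lO_{ml}\,w_j(a_l).
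$$
This is \eqref{BC}. Moreover $\ell(w_j)=\sum_mA_m\phi^m_j=1$.

Therefore every $x_j$ is an eigenvalue of the same operator $Y_\theta$, and $w_j$ is its normalized eigenfunction. By \eqref{sigma}, $p_j=\int\la|w_j|^2d\la$. Proposition \ref{waves} now gives $\gamma\subset W(E,\theta)$.

Lastly, by \eqref{sigma} and \eqref{hL}, the quantity
$$
(L^2)_{00}=p_0^2+\sum_{k\ne0}x_k^{-2}
$$
equals $\int\la^2|w_0|^2d\la$ both for $\gamma$ and for $W(E,\theta)$. A missing particle would make it strictly smaller for $\gamma$. So $\gamma=W(E,\theta)$. The invariant set $\W_E$ has full $P_0$-measure, and hence full $P$-measure.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{main section}
We apply Theorem \ref{rigid} twice. Its first half identifies $\mu_0$, and its second half identifies the local limits at time $T$.

\begin{proof}(Theorem \ref{main}.) Global existence is Lemma \ref{global}. Take $\Lambda$ from that lemma with $T_0=|T|+1$.

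{\bf Part 1: local limits.} The functions $X\mapsto\gamma^\ep(X,T)$ take values in the compact space $\X_\Lambda$. By weak-$*$ compactness in the dual of $L^1(\R;C(\X_\Lambda))$, any sequence $\ep\to0$ has a subsequence that generates a Young measure. That is, there are probability measures $P_X$ on $\X_\Lambda$ with
\be\label{young}
\int\Psi\big(X,\gamma^\ep(X,T)\big)\,dX\to\iint\Psi(X,\gamma)\,dP_X(\gamma)\,dX
\ee
for all $\Psi\in L^1(\R;C(\X_\Lambda))$. Since $\tau_s\gamma^\ep(X,T)=\gamma^\ep(X+\ep s,T)$, testing with countably many continuous $\Psi$ and rational $s$ shows that almost every $P_X$ is translation invariant.

Take $\Psi=\varphi(X)\sum_j\zeta(x_j)h(L)_{jj}$ with $\varphi,\zeta\in C_c^\infty$, $\int\zeta=1$ and $h$ a polynomial. This is allowed by Lemma \ref{local}. The left side of \eqref{young} is
$$
\sum_jh(L)_{jj}\int\varphi(X)\,\zeta(x_j-X/\ep)\,dX=\int\varphi h\,d\mu^\ep_T+O(\ep).
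$$
So along the subsequence
\be\label{disint}
\mu_T^\ep\to d\nu_{P_X}(\la)\,dX.
\ee

{\bf Part 2: the initial data.} Apply Part 1 at time zero. By Theorem \ref{rigid}, every limit point of $\mu_0^\ep$ has a density $g(X,\la)/2\pi$ with $0\le g\le1$. By \eqref{H2}, for almost every $X$ the functions $g(X,\cdot)$ and $1_{\Omega_0}(X,\cdot)$ have the same moments of orders $0$, $1$ and $2$. Therefore
$$
\int\big(g-1_{\Omega_0}\big)(X,\la)\,\big(\la-\la_-(X)\big)\big(\la-\la_+(X)\big)\,d\la=0 .
$$
The integrand is nonnegative, so $g=1_{\Omega_0}$. Thus $\mu^\ep_0\to(2\pi)^{-1}1_{\Omega_0}\,dX\,d\la$.

The flow $\Phi_T$ preserves area, so Proposition \ref{transport} gives
\be\label{sea}
\mu^\ep_T\to(2\pi)^{-1}1_{\Omega_T}\,dX\,d\la .
\ee
Taking $h=1,\la,\la^2/2$ proves (a).

{\bf Part 3: the bands.} The boundary of $\Omega_0$ lies in the graphs of $\la_\pm$, completed by vertical segments at the discontinuities. These curves are locally rectifiable because $\la_\pm$ have locally bounded variation. So are their images under the diffeomorphism $\Phi_T$, and only a bounded piece of each curve is mapped into a given bounded range of $X$.

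By Banach's indicatrix theorem, a rectifiable curve meets almost every vertical line in a finite set. So for almost every $X$ the bounded set $E(X,T)$ has finite boundary. It is then a band set up to finitely many points. Its number of bands and its endpoints are measurable in $X$, and it lies in $[-\Lambda,\Lambda]$ by \eqref{sea}.

{\bf Part 4: the oscillations.} By \eqref{disint} and \eqref{sea}, $d\nu_{P_X}=1_{E(X,T)}\,d\la/2\pi$. Theorem \ref{rigid} gives
\be\label{support}
P_X\big(\W_{E(X,T)}\big)=1\quad\text{for almost every }X.
\ee
Use $\Psi=1_{\{|X|\le R\}}\,d(\gamma,\W_{E(X,T)})$ in \eqref{young}. The limit is zero for every subsequence, so
\be\label{static}
\int_{-R}^Rd\big(\gamma^\ep(X,T),\W_{E(X,T)}\big)\,dX\to0 .
\ee

We now extend this to microscopic times $|s|\le S$. Consider a sequence of motions in $\X_\Lambda$ which solve \eqref{CM} up to forces tending uniformly to zero, and whose configurations at $s=0$ converge to some $\gamma_*$. Their velocities and accelerations are bounded. Particles beyond distance $R'$ exert a force $O(R'^{-2})$. By Arzel\`a-Ascoli, a subsequence converges uniformly on $|s|\le S$ to a solution of \eqref{CM} with data $\gamma_*$. That solution is unique by Lemma \ref{global}.

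Since $\X_\Lambda$ is compact, it follows that for each $\delta>0$ there is $\delta'>0$ with the following property. If $\ep<\delta'$, $E\subset[-\Lambda,\Lambda]$ and $d(\gamma^\ep(X,T),W(E,\theta))<\delta'$, then
$$
\max_{|s|\le S}d\big(\gamma^\ep(X,T+\ep s),W(E,\theta+s\omega)\big)<\delta .
$$
Together with \eqref{static} and the boundedness of $d$, this proves (b).

{\bf Part 5: equidistribution.} Suppose the wave numbers of $E=E(X,T)$ are rationally independent. By \eqref{shift} and the Kronecker-Weyl theorem, for every $\gamma\in\W_E$,
$$
\lim_{N\to\infty}\frac1N\int_0^N\Psi(\tau_s\gamma)\,ds=\int_{\T^n}\Psi(W(E,\theta))\,\frac{d\theta}{(2\pi)^n}.
$$
Integrate this against $P_X$. By \eqref{support} and translation invariance, the right side equals $\int\Psi\,dP_X$. It does not depend on the subsequence, so \eqref{young} proves (c).

{\bf Part 6: analytic data.} The argument is a special case of the classical converse to Abel's theorem, and we give it in full.

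Let $\mathcal U$ be the set of $(X,T)$ with $T\ne0$ for which all real roots $y$ of the two equations $y+T\la_\pm(y)=X$ are simple. It is open because $\la_\pm$ are bounded. By Sard's theorem it contains almost every $X$, for each $T\ne0$. On $\mathcal U$, \eqref{free} and $\la_-<\la_+$ show that the endpoints of $E(X,T)$ are exactly the numbers $\la=(X-y)/T=\la_\pm(y)$. Locally they are distinct analytic functions of $(X,T)$ which solve $\partial_T\la+\la\partial_X\la=0$.

Cover $\mathcal U$ by countably many compact rectangles contained in it. We claim that for $q\in\Z^n\setminus\{0\}$ the analytic function $q\cdot\kappa$ does not vanish identically on such a rectangle. Given this, it has finitely many zeros in $X$ for all but finitely many $T$. A countable union over $q$ and the rectangles then proves (d).

Suppose that $q\cdot\kappa\equiv0$. Let $\la_1,\dots,\la_N$ be the endpoints of the bands with $q_m\ne0$, so that $\sum c_i\la_i\equiv0$ with nonzero constants $c_i$. The sums $s_r:=\sum c_i\la_i^r$ satisfy
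$$
s_0=s_1=0\quad\text{and}\quad r\,\partial_Xs_{r+1}=-(r+1)\,\partial_Ts_r .
$$
By induction $\partial_X^rs_r=0$, so each $s_r$ is a polynomial in $X$. Fix $T$ and write $\prod_i(z-\la_i)=z^N+\sum_{l<N}\beta_lz^l$. Then
$$
s_{r+N}+\sum_{l<N}\beta_l\,s_{r+l}=0,\qquad r=0,\dots,N-1 .
$$
This linear system has determinant $\prod_ic_i\prod_{i<l}(\la_i-\la_l)^2\ne0$. So the $\beta_l$ are rational in $X$, and each $\la_i$ is algebraic in $X$.

The points $(X-T\la_i,\la_i)$ therefore trace an algebraic arc in the graph of $\la_+$ or $\la_-$. By analyticity that function is not transcendental, so it is constant. A constant function supplies only one endpoint, and $N\ge2$. Hence both of $\la_\pm$ are constant. But then $n=1$ and $q\cdot\kappa=2\pi\rho_0q\neq0$. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABW} A.~G. Abanov, E.~Bettelheim, and P.~Wiegmann. Integrable hydrodynamics of Calogero-Sutherland model: bidirectional Benjamin-Ono equation. {\em J. Phys. A}, 42:135201, 2009.

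\bibitem{BGGM} E.~Blackstone, L.~Gassot, P.~G\'erard, and P.~D. Miller. The Benjamin-Ono equation in the zero-dispersion limit for rational initial data: generation of dispersive shock waves. Preprint, 2024.

\bibitem{BE} V.~B. Bulchandani and F.~H.~L. Essler. Microscopically exact transport equation for the quantum Calogero model. arXiv:2609.03018.

\bibitem{BKMC} V.~B. Bulchandani, M.~Kulkarni, J.~E. Moore, and X.~Cao. Quasiparticle kinetic theory for Calogero models. arXiv:2107.06157.

\bibitem{DVJ} D.~J. Daley and D.~Vere-Jones. {\em An Introduction to the Theory of Point Processes, Vol. II}. Springer, second edition, 2008.

\bibitem{DM} P.~Deift and K.~T-R McLaughlin. A continuum limit of the Toda lattice. {\em Mem. Amer. Math. Soc.}, 131(624), 1998.

\bibitem{DVZ} P.~Deift, S.~Venakides, and X.~Zhou. New results in small dispersion KdV by an extension of the steepest descent method for Riemann-Hilbert problems. {\em Internat. Math. Res. Notices}, no.~6, 1997.

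\bibitem{DK} S.~Yu. Dobrokhotov and I.~M. Krichever. Multi-phase solutions of the Benjamin-Ono equation and their averaging. {\em Math. Notes}, 49:583--594, 1991.

\bibitem{GGM} L.~Gassot, P.~G\'erard, and P.~D. Miller. An explicit formula for the solution of the Benjamin-Ono equation and its applications. arXiv:2610.00770.

\bibitem{IP} B.~Ingimarson and R.~L. Pego. On long waves and solitons in particle lattices with forces of infinite range. arXiv:2310.02271.

\bibitem{K} S.~Kotani. Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators. In {\em Stochastic Analysis (Katata/Kyoto, 1982)}, pages 225--247. North-Holland, 1984.

\bibitem{KS} P.~Kurasov and P.~Sarnak. Stable polynomials and crystalline measures. {\em J. Math. Phys.}, 61:083501, 2020.

\bibitem{LL} P.~D. Lax and C.~D. Levermore. The small dispersion limit of the Korteweg-de Vries equation I--III. {\em Comm. Pure Appl. Math.}, 36, 1983.

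\bibitem{Moll} A.~Moll. Finite gap conditions and small dispersion asymptotics for the classical periodic Benjamin-Ono equation. arXiv:1901.04089.

\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan. Hilbert's inequality. {\em J. London Math. Soc. (2)}, 8:73--82, 1974.

\bibitem{M} J.~Moser. Three integrable Hamiltonian systems connected with isospectral deformations. {\em Adv. Math.}, 16:197--220, 1975.

\bibitem{OVY} S.~Olla, S.~R.~S. Varadhan, and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. {\em Comm. Math. Phys.}, 155:523--560, 1993.

\bibitem{OP} M.~A. Olshanetsky and A.~M. Perelomov. Classical integrable finite-dimensional systems related to Lie algebras. {\em Phys. Rep.}, 71:313--400, 1981.

\bibitem{P} A.~P. Polychronakos. Waves and solitons in the continuum limit of the Calogero-Sutherland model. {\em Phys. Rev. Lett.}, 74:5153, 1995.

\bibitem{VDO} S.~Venakides, P.~Deift, and R.~Oba. The Toda shock problem. {\em Comm. Pure Appl. Math.}, 44:1171--1242, 1991.

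\bibitem{W} J.~D. Wright. Approximation of Calogero-Moser lattices by Benjamin-Ono equations. arXiv:2312.09941.

\end{thebibliography}
\end{document}
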